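\documentclass{amsart}
\usepackage{amsmath,amssymb,tikz}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\ic}{\mathbf{IC}}
\newcommand{\uH}{\underline{H}}
\newcommand{\pH}{{}^p\underline{H}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\bi}{\mathbf{i}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\title{Torsion explosion in Schubert varieties of optimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

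\begin{document}

\begin{abstract}
For every $M\ge2$ we construct a single Schubert variety of type $A$ and of dimension $O(\log M)$ whose local intersection cohomology has $p$-torsion for all primes $p\le M$. This order of growth is optimal: the number of primes occurring as torsion in dimension at most $L$, over all ranks, is $e^{\Theta(L)}$. Williamson's examples give primes of size $e^{c\sqrt L}$. We deduce that for every large prime $p$ the James conjecture fails for a symmetric group on $O(p\log p)$ letters.
\end{abstract}

\maketitle

\section{Introduction}

Let $X_w$ be the Schubert variety in the complex flag variety of $GL_N$ attached to $w\in S_N$. Its dimension is the length $\ell(w)$. We say that $X_w$ \emph{has $p$-torsion} if a stalk or costalk of the integral intersection cohomology complex $\ic(X_w,\Z)$ does. By work of Soergel \cite{Soe} and the theory of parity sheaves \cite{JMW}, such torsion obstructs the use of Kazhdan--Lusztig polynomials in characteristic $p$. One would therefore like to know how large a Schubert variety must be before a given prime can appear.

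Braden found the first torsion in type $A$ (see the appendix to \cite{WB}), and Polo showed that every prime occurs. Williamson \cite[Theorem 1.1]{W} then realised certain integers $\kappa$ from Schubert calculus as $1\times1$ intersection forms. With Kontorovich and McNamara he deduced that torsion primes grow at least exponentially in $N$. Goertzen, Lacabanne, Tubbenhauer and Vaz \cite[Theorems 1B.1 and 1C.1]{GLTV} have recently used $\mathfrak{sl}_3$ foams to realise every integer $\kappa\ge2$ with $N=O(\log\kappa)$. In another direction, Baine and Tubbenhauer \cite{BT} show that for fixed $p$ almost all Schubert varieties have $p$-torsion.

These results produce $p$-torsion in dimension $O((\log p)^2)$, on a variety which depends on $p$. The square is built into Williamson's construction. Each multiplication in his formula for $\kappa$ uses a new strand, and all new strands on the same side cross one another. On the other hand, upper bounds such as those of Fiebig \cite{F} and \cite[\S4I]{GLTV} are governed by the size $2^{\ell(w)}$ of a Bott--Samelson module. Measured by dimension, there is thus a gap between $\log p$ and $(\log p)^2$. In this paper we close it.

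\subsection{Main result}
Write $\uH_w$ and $\pH_w$ for the Kazhdan--Lusztig and $p$-canonical bases.

\begin{thm}\label{thm:main}
For every $r\ge1$ there is an explicit permutation $w_r\in S_{21r+9}$ of length $170r+12$ with the following property. For every integer $\kappa$ with $2^r<\kappa\le2^{r+1}$, the group $\Z/\kappa\Z$ is a cohomology group of some costalk of $\ic(X_{w_r},\Z)$.

In particular $X_{w_r}$ has $p$-torsion, and $\pH_{w_r}\ne\uH_{w_r}$, for every prime $p\le2^{r+1}$.
\end{thm}

As in \cite{W}, each $\kappa$ comes from an intersection form $(\pm\kappa)$. Here the length is linear in $\log\kappa$, and exponentially many values of $\kappa$ occur on the same variety. Up to constants, no collection of Schubert varieties does better:

\begin{thm}\label{thm:sharp}
Let $\mathcal T(L)$ be the set of primes $p$ such that some $X_w$ of dimension at most $L$, in any rank, has $p$-torsion. There are absolute constants $C>c>1$ such that, for all large $L$,
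\[
\{p: p\le c^L\}\subset\mathcal T(L)\qquad\text{and}\qquad \sum_{p\in\mathcal T(L)}\log_2p\le C^L .
\]
\end{thm}

Thus the size of $\mathcal T(L)$ and the least prime outside $\mathcal T(L)$ are both $e^{\Theta(L)}$. The least dimension in which $p$-torsion occurs is at most $170\log_2p+12$ for every $p$. It exceeds $\frac12\log_Cp$ for all but $O(\sqrt M)$ of the primes $p\le M$.

The James conjecture \cite{James} predicts that, for $k<p^2$, the simple modules of the Hecke algebra of $S_k$ at a complex primitive $p$-th root of unity stay simple on reduction to $\F_pS_k$. The counter-examples of \cite[\S8]{W} and \cite{GLTV} have $k=p\binom N2$, which is of order $p(\log p)^2$. It is suggested in \cite[Remark 1D.3]{GLTV} that $k=O(p\log p)$ might be attainable along some sequence of primes. We obtain this for all large primes.

\begin{thm}\label{thm:james}
There is a constant $C$ such that, for every sufficiently large prime $p$, the James conjecture fails in characteristic $p$ for some $S_k$ with $k\le Cp\log p$. In particular it fails in a block of weight at most $C\log p$.
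\end{thm}

\subsection{Counting orientations}
We use many small flag varieties placed side by side, each interacting with boundedly many others. The relevant fibres are smooth, so the intersection forms are Euler numbers. This is the method of Williamson's geometric proof \cite{WT}.

Our Euler numbers count orientations of a ladder-like graph. Orientation counts on such graphs, and the use of binary digits to prescribe their values, appear for foams in \cite[\S1B]{GLTV}, which is the work closest to ours. There are two new ingredients. The first is a wiring which realises the ladder with linearly many crossings. The second is a switch beside each rung, which lets us choose the binary digits by moving to different points of one Schubert variety.

\subsection{Note to the reader}
Our optimality statement concerns dimension. The rank of our examples is of order $\log p$, as in \cite{W,GLTV}, and we do not determine the growth of torsion as a function of the rank. Nor do we determine the largest element of $\mathcal T(L)$, for which Theorem \ref{thm:sharp} gives only a doubly exponential upper bound. We do not claim that Theorem \ref{thm:james} is optimal.

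\subsection{Structure of the paper}
\begin{description}
\item[\S\ref{sec:back}] We recall parity sheaves and Soergel modules.
\item[\S\ref{sec:IF}] We compute torsion for a class of model singularities.
\item[\S\ref{sec:proof}] We find these singularities in $X_{w_r}$.
\item[\S\ref{sec:opt}] We prove Theorem \ref{thm:sharp}.
\item[\S\ref{sec:lusztig}--\ref{sec:james}] We turn to the conjectures of Lusztig and James.
\end{description}

\section{Parity sheaves and Soergel modules}\label{sec:back}

Varieties are complex and dimensions are complex dimensions. The complex $\ic(Y,\Z)$ is given by Deligne's construction, starting from $\Z[\dim Y]$ on the smooth locus. It commutes with smooth pull-back up to shift.

The element $\pH_w$ records the stalks of the indecomposable parity sheaf on $X_w$ with coefficients in $\F_p$. We have
\begin{equation}\label{eq:pcan}
\pH_w=\sum_{x\le w}{}^pa_{x,w}\uH_x,\qquad {}^pa_{w,w}=1,\quad {}^pa_{x,w}\in\Z_{\ge0}[v^{\pm1}]
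\end{equation}
by \cite[Proposition 4.2]{JW}. The following is well known.

\begin{lem}\label{lem:parity}
If $X_w$ has $p$-torsion then $\pH_w\ne\uH_w$.
\end{lem}

\begin{proof}
The indecomposable parity sheaf over $\Z_p$ has free stalks and costalks, and reduces to the one over $\F_p$ \cite[\S2.5]{JMW}. If $\pH_w=\uH_w$, it satisfies the degree conditions which characterise $\ic(X_w,\Z_p)=\ic(X_w,\Z)\otimes\Z_p$.
\end{proof}

Let $R=\Z[x_1,\dots,x_N]$. For a reduced expression $w=t_1\cdots t_l$ consider the graded $R$-module
\begin{equation}\label{eq:D}
D=R\otimes_{R^{t_l}}\cdots\otimes_{R^{t_2}}R\otimes_{R^{t_1}}\Z .
\end{equation}
It is free of rank $2^l$ over $\Z$, and its lowest component $D^0$ has rank one. Over $\Bbbk=\Q$ or $\F_p$, exactly one summand in a decomposition of $D\otimes\Bbbk$ into indecomposable graded modules is non-zero in degree $0$. This is the Soergel module $D_w(\Bbbk)$. Its dimension is the sum of the coefficients of $\uH_w$ in the standard basis at $v=1$ when $\Bbbk=\Q$. For $\Bbbk=\F_p$ with $p>N$ the same holds with $\pH_w$ (see \cite{Soe} and \cite[\S3]{W}). Hence, by \eqref{eq:pcan}, for $p>N$:
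\begin{equation}\label{eq:dim}
\dim D_w(\F_p)\le\dim D_w(\Q)\quad\Longrightarrow\quad\pH_w=\uH_w .
\end{equation}

\section{Intersection forms}\label{sec:IF}

A \emph{cable} $a$ of type $(i,j)\in\{1,2\}^2$ consists of a vector space $V_a$ with basis $e_1,\dots,e_{n_a}$, where $n_a=\max(i,j)+1$, and a smooth Schubert variety $F_a$ of flags in $V_a$. We write a flag as $\ell_a\subset H_a$, with $\ell_a$ a line and $H_a$ a hyperplane. The variety $F_a$ is given by
\begin{itemize}
\item no condition, in types $(1,1)$ and $(2,2)$;
\item the condition $e_1\in H_a$, in type $(2,1)$;
\item the condition $\ell_a\subset\langle e_1,e_2\rangle$, in type $(1,2)$.
\end{itemize}
The lines $\ell_a\subset V_a$ and $H_a^\perp\subset V_a^*$ range over a $\PP^i$ and a $\PP^j$. We call them the left and right \emph{ports} of $a$, of \emph{weights} $i$ and $j$. In type $(1,1)$ a symplectic form on $V_a$ identifies the two ports, and we regard them as a single port. In the other types $F_a$ is a hypersurface of bidegree $(1,1)$ in $\PP^i\times\PP^j$. For a port $v$ we write $m_v$ for its weight, $\LC_v\subset W_v$ for its line and ambient space, and $h_v=-c_1(\LC_v)$.

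A \emph{network} is a finite set of cables together with finite sets of \emph{contacts} and \emph{dots}. A contact $(a,b)$ joins the right port of a cable $a$ to the left port of another cable $b$. A dot sits at a port. On $F=\prod F_a$ we have a vector bundle and a proper map
\[
g:\ \NC=\bigoplus_{\text{contacts }vv'}\LC_v\otimes\LC_{v'}\oplus\bigoplus_{\text{dots }v}\LC_v\ \longrightarrow\ \bigoplus_{\text{contacts }vv'}W_v\otimes W_{v'}\oplus\bigoplus_{\text{dots }v}W_v .
\]
The image $Y$ of $g$ is the \emph{variety of the network}. Note that $g^{-1}(0)=F$.

The \emph{graph} $\Gamma$ of the network has the ports as vertices. It has an edge for each contact, a loop for each dot, and an \emph{internal} edge joining the two ports of each cable not of type $(1,1)$. An orientation is \emph{admissible} if exactly $m_v$ edges end at each vertex $v$. (A loop has one orientation, and counts once.)

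\begin{prop}\label{prop:local}
Suppose that $\Gamma$ has at least two vertices and has a strongly connected admissible orientation. Let $\kappa$ be the number of all admissible orientations, that is, the coefficient of $\prod h_v^{m_v}$ in the polynomial
\begin{equation}\label{eq:kappa}
\prod_{\text{non-loop edges }vv'}(h_v+h_{v'})\prod_{\text{loops }v}h_v .
\end{equation}
Then $H^1(i^!\ic(Y,\Z))\cong\Z/\kappa\Z$, where $i$ is the inclusion of $0$.
\end{prop}

\begin{proof}
\emph{Step 1: the Euler number.} The number of edges is $\sum m_v$, and $\dim F$ is $\sum m_v$ minus the number of internal edges. Hence $\NC$ has rank $m:=\dim F$. The internal edges in \eqref{eq:kappa} give the class of $F$ in $\prod\PP^{m_v}$, and the other factors give $(-1)^me(\NC)$. So the self-intersection of $F$ in $\NC$ is $(-1)^m\kappa$.

\emph{Step 2: $g$ is a small resolution over $Y\setminus\{0\}$.} By strong connectivity each vertex meets at least two non-loop edges, and hence meets a contact. A non-zero component of $g(z)$ determines the lines at its ports. Thus $g$ is birational onto $Y$.

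Fix a non-empty set $T$ of contacts and dots. Consider the pairs $z\ne z'$ in $\NC$ with $g(z)=g(z')$, such that the non-zero components of $g(z)$ are exactly those in $T$. Let $J$ be the set of ports met by $T$. If $J$ contains every port there are no such pairs, so assume that it does not.

Let $F_J$ be the image of $F$ in $\prod_{v\in J}\PP^{m_v}$. Its dimension is $\sum_{v\in J}m_v$ minus the number of internal edges with both ends in $J$. In our orientation some edge enters $J$ from outside. Hence fewer than $\sum_{v\in J}m_v$ edges have both ends in $J$, and so
\[
|T|<\dim F_J .
\]
The map $F\to F_J$ is a product of fibre bundles and blow-ups of a point of $\PP^2$. Therefore $\dim F\times_{F_J}F=2m-\dim F_J$. Our pairs form a set of dimension at most $|T|+2m-\dim F_J<2m=\dim\NC$. It follows that, for $k>0$, the locus in $Y\setminus\{0\}$ with fibres of dimension $k$ has codimension greater than $2k$.

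\emph{Step 3.} By Step 2, the restriction of $\ic(Y,\Z)$ to $Y\setminus\{0\}$ agrees with that of $Rg_*\Z[2m]$. Call it $K$, and let $j$ be the inclusion of $Y\setminus\{0\}$. Then $\ic(Y,\Z)=\tau_{<0}Rj_*K$, and so
\[
H^1(i^!\ic(Y,\Z))=H^0(i^*Rj_*K)=H^{2m}(\NC\setminus F,\Z).
\]
By the Gysin sequence and the vanishing of $H^1(F)$, this is the cokernel of $e(\NC):H^0(F)\to H^{2m}(F)$. Now apply Step 1.
\end{proof}

The next lemma will provide our switches. Suppose that $y,y'$ are cables of type $(1,1)$ which carry no dots and are joined by exactly one contact. To \emph{freeze} $(y,y')$ is to delete both cables and this contact, and to replace every other contact involving them by a dot at its remaining end.

\begin{lem}\label{lem:freeze}
Let $Y'$ be the variety of the network obtained by freezing $(y,y')$. Then $\C^*\times\C^2\times Y'$ is isomorphic to an open subset of $Y$.
\end{lem}

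\begin{proof}
The component $\phi\in V_y\otimes V_{y'}$ of a point of $Y$ has rank at most one. Let $Y^\circ$ be the open subset on which the coefficient of $e_1\otimes e_1$ in $\phi$ is non-zero. Let $\C^*$ scale $\phi$, and let $\C^2$ act on all components through the lower unitriangular subgroups of $SL(V_y)$ and $SL(V_{y'})$. The group $\C^*\times\C^2$ preserves $Y^\circ$ and acts simply transitively on the possible values of $\phi$. So $Y^\circ$ is the product of this group with the locus $\phi=e_1\otimes e_1$. On that locus $\ell_y$ and $\ell_{y'}$ are constant, which identifies it with $Y'$.
\end{proof}

\section{Proof of the theorem}\label{sec:proof}

\subsection{From networks to Schubert varieties}
A \emph{diagram} is a row of cables together with a finite sequence of moves. Each move involves two cables which are adjacent at that moment. It is either a \emph{crossing}, which exchanges them, or a \emph{contact} $(a,b)$, with $a$ on the left, which leaves them in place. We require that each pair of cables be involved in at most one move. The contacts of a diagram form a network without dots.

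Let $\C^N=\bigoplus V_a$, with the bases concatenated in the initial order. Let $G=GL_N$ and let $B$ be the subgroup of upper triangular matrices. Then $F$ is a Schubert variety in $G/B$. View each cable $a$ as $n_a$ parallel strands, and translate the moves into a word $s_{i_1}\cdots s_{i_l}$ as follows. A contact gives the simple reflection at the boundary between its two cables. A crossing of $a$ and $b$ gives a reduced word, of length $n_an_b$, for the permutation exchanging the two blocks of strands.

Let $\widetilde X$ be the variety of sequences of flags $(E^0,\dots,E^l)$ such that $E^0\in F$ and $E^j$ differs from $E^{j-1}$ at most in its subspace of dimension $i_j$. It is a smooth irreducible projective $B$-variety. Let $x\in G/P$ be the partial flag obtained by adding the $V_a$ one at a time in their final order. Let $f:\widetilde X\to G/P$ send a sequence to the image of $E^l$. Then $X=f(\widetilde X)$ is a Schubert variety.

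\begin{prop}\label{prop:slice}
Let $\nu=\sum n_an_b$, summed over all crossings. Then $\C^\nu\times Y$ is isomorphic to an open subset of $X$, over which $f$ becomes $\mathrm{id}\times g$.
\end{prop}

\begin{proof}
Write $a\prec b$ if $a$ precedes $b$ in both the initial and the final order. In this case $a$ precedes $b$ at all times. Let $U$ be the unipotent group with Lie algebra $\bigoplus_{a\prec b}\Hom(V_a,V_b)$. Define $U'$ in the same way from the pairs in which $a$ precedes $b$ finally but not initially. Then $U'\subset B$ has dimension $\nu$, and $(u',u)\mapsto u'ux$ is an open embedding of $U'\times U$ in $G/P$. By equivariance the preimage of this open set is $U'\times f^{-1}(Ux)$. So $f^{-1}(Ux)$, if non-empty, is smooth and irreducible of dimension $\dim\widetilde X-\nu=\dim\NC$.

We construct a map $\Psi:\NC\to f^{-1}(Ux)$. A point of $\NC$ consists of a flag in each $V_a$ and, for each contact $e=(a,b)$, a map
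\[
\phi_e\in H_a^\perp\otimes\ell_b=\Hom(V_a/H_a,\ell_b)\subset\End(\C^N).
\]
Read the word from the left, allowing only the letters from crossings to move the strands. After $j$ letters the positions of the strands prescribe a shuffle $\bar E^j$ of the flags in the $V_a$. If the $j$-th letter comes from a contact $e$, then $\bar E^j=\bar E^{j-1}$, and $1+\phi_e$ fixes all subspaces of this flag except possibly the one of dimension $i_j$. Let $u_j\in U$ be the product, in order, of the $1+\phi_e$ for the contacts among the first $j$ letters. Then
\[
\Psi=(u_0\bar E^0,u_1\bar E^1,\dots,u_l\bar E^l)
\]
is a point of $\widetilde X$ with image $u_lx$. From this sequence one recovers the point of $F$ and then each $\phi_e$ in turn. So $\Psi$ is injective.

If $e=(a,b)$ is a contact then $a$ and $b$ are adjacent at some moment, so there is no $c$ with $a\prec c\prec b$. Hence the component of $u_l$ in $\Hom(V_a,V_b)$ is exactly $\phi_e$. The map
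\[
\iota:\bigoplus_{e=(a,b)}\Hom(V_a,V_b)\to Ux,\qquad(\phi_e)\mapsto\prod_e(1+\phi_e)\,x
\]
therefore has a left inverse, and is a closed embedding. As $f\circ\Psi=\iota\circ g$ is proper, so is $\Psi$. An injective proper map between smooth irreducible complex varieties of equal dimension is an isomorphism. The proposition follows.
\end{proof}

\subsection{The permutation $w_r$}\label{sec:wr}
A \emph{bundle} is a sequence of consecutive cables. A contact between adjacent bundles is a contact between their facing cables. To cross two adjacent bundles is to cross every cable of one with every cable of the other. A \emph{diamond} on four consecutive bundles $Q_1,Q_2,Q_3,Q_4$ is the following sequence of moves:
\[
\text{contacts }(Q_1,Q_2),(Q_3,Q_4);\quad\text{cross }Q_2,Q_3;\quad\text{contacts }(Q_1,Q_3),(Q_2,Q_4).
\]

\begin{remark}
For a single diamond on four cables of type $(1,1)$, the graph $\Gamma$ is a square and $\kappa=2$. We obtain $2$-torsion in a Schubert variety of dimension $16$ in the flag variety of $GL_8$. Compare the singularity of Kashiwara and Saito \cite{KSa,WJ}.
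\end{remark}

Fix $r\ge1$ and consider the bundles
\[
\sA_t=(a_t,y_t,y_t',z_t,z_t'),\quad\sB_t=(b_t,c_t,c_t',d_t)\quad(0\le t<r),\qquad\sA_r=(a_r),\quad\sB_r=(b_r),
\]
together with two further cables $o,o'$. The cable $a_0$ has type $(1,2)$, and $a_1,\dots,a_{r-1}$ have type $(2,2)$. The cables $a_r$, $b_1,\dots,b_r$ and $d_0,\dots,d_{r-1}$ have type $(2,1)$. All others have type $(1,1)$. The initial order is
\[
o\mid\sA_0\,\sB_0\mid\sB_1\,\sA_1\mid\sA_2\,\sB_2\mid\sB_3\,\sA_3\mid\cdots\mid o' .
\]
The moves come in six rounds.
\begin{enumerate}
\item For each $t<r$, make the contacts $(y_t,y_t')$ and $(z_t,z_t')$, and a diamond on $b_t,c_t,c_t',d_t$.
\item At each bar with $\sA_t$ on its left and $\sA_{t+1}$ on its right, make a diamond on $a_t,(y_t,y_t'),(z_t,z_t'),a_{t+1}$. At every other bar make a contact.
\item Cross $\sA_t$ with $\sB_t$ for even $t$. Every pair now reads $\sB_t\,\sA_t$.
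\item For each $t<r$, make a contact between $\sA_t$ and $\sB_{t+1}$.
\item Cross $\sA_t$ with $\sB_t$ for odd $t$.
\item Apply the rule of round (2) again.
\end{enumerate}
The bar between pairs $t$ and $t+1$ separates $\sA_t$ from $\sA_{t+1}$ in one of rounds (2) and (6), and $\sB_t$ from $\sB_{t+1}$ in the other. The contact in round (4) joins $b_{t+1}$ to $z_t'$ for even $t$, and to $y_t'$ for odd $t$. From now on we exchange the names $y$ and $z$ for odd $t$, so that it is always $z_t'$. The contacts are then $(o,a_0)$, $(o,b_0)$, $(a_r,o')$, $(b_r,o')$ and, for each $t<r$, the following twelve:
\[
\begin{tikzpicture}[xscale=1.7,yscale=0.55]
\node (a) at (0,3) {$a_t$}; \node (A) at (3,3) {$a_{t+1}$};
\node (y) at (1,4) {$y_t$}; \node (Y) at (2,4) {$y_t'$};
\node (z) at (1,2) {$z_t$}; \node (Z) at (2,2) {$z_t'$};
\node (b) at (0,-0.5) {$b_t$}; \node (B) at (3,-0.5) {$b_{t+1}$};
\node (c) at (1,0.5) {$c_t$}; \node (C) at (1,-1.5) {$c_t'$};
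\node (d) at (2,-0.5) {$d_t$};
\draw (a)--(y)--(Y)--(A); \draw (a)--(z)--(Z)--(A);
\draw (b)--(c)--(d)--(B); \draw (b)--(C)--(d); \draw (Z)--(B);
\end{tikzpicture}
\]
We call $(z_t',b_{t+1})$ a \emph{rung}. The crossings are those of $c_t$ with $c_t'$, of $(y_t,y_t')$ with $(z_t,z_t')$, and of $\sA_t$ with $\sB_t$. No pair of cables is used twice, so this is a diagram. We define $X_{w_r}$ to be the preimage of $X\subset G/P$ in $G/B$.

\begin{lem}\label{lem:size}
We have $N=21r+9$ and $\ell(w_r)=170r+12$. Moreover there is a constant $d$, independent of $r$, such that $\sigma(j)<\sigma(j+d)$ for all $\sigma\le w_r$ and $1\le j\le N-d$.
\end{lem}

\begin{proof}
There are $6r+3$ cables with $n_a=2$ and $3r+1$ with $n_a=3$. Of the latter, $r-1$ have type $(2,2)$. So $N=21r+9$, $\dim P/B=15r+6$ and $\dim F=13r+4$. There are $12r+4$ contacts, and
\[
\nu=(4+16)r+11\cdot9+11\cdot10\,(r-1)+3\cdot3=130r-2 .
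\]
Every port meets a contact, so $g$ is birational. Hence
\[
\ell(w_r)=(15r+6)+(13r+4)+(12r+4)+(130r-2)=170r+12 .
\]

Any flag in $X_{w_r}$ is reached from the standard flag in eight stages: the choice of $E^0$, the six rounds, and a move in a fibre of $G/B\to G/P$. Each stage leaves unchanged either the subspaces at all bars, or the subspaces at the boundaries between $\sA_t$ and $\sB_t$ for all $t$. A pair has at most $21$ strands. So if a stage changes $E$ to $E'$, then $E_j'\subset E_{j+42}$ and $E_j\subset E'_{j+42}$. It follows that $|\sigma(j)-j|\le8\cdot42$ for $\sigma\le w_r$, and we may take $d=16\cdot42+1$.
\end{proof}

\subsection{Choosing the digits}
Fix $\varepsilon=(\varepsilon_0,\dots,\varepsilon_{r-1})\in\{0,1\}^r$. For each $t$, freeze $(y_t,y_t')$ if $\varepsilon_t=1$ and $(z_t,z_t')$ if $\varepsilon_t=0$. Let $\Gamma_\varepsilon$ and $Y_\varepsilon$ be the graph and the variety of the resulting network.

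In either case a dot appears at the right port of $a_t$ and at the left port of $a_{t+1}$. If $\varepsilon_t=1$ the rung survives. If $\varepsilon_t=0$ it becomes a dot at the left port of $b_{t+1}$. Thus $\Gamma_\varepsilon$ consists of:
\begin{itemize}
\item an upper path from $o$ to $o'$, with one loop at each of its vertices of weight $2$;
\item a lower chain from $o$ to $o'$, through the cables $b_t,c_t,c_t',d_t$;
\item a rung or a loop at the left port of each of $b_1,\dots,b_r$.
\end{itemize}

\begin{lem}\label{lem:count}
The graph $\Gamma_\varepsilon$ has a strongly connected admissible orientation. The number of all its admissible orientations is
\[
\kappa_\varepsilon=1+2^r+\sum_{t=0}^{r-1}\varepsilon_t2^{r-1-t}.
\]
\end{lem}

\begin{proof}
Orient the lower chain from $o$ to $o'$, the upper path from $o'$ to $o$, and the rungs downwards. Each upper vertex receives one edge of the path, and a loop if its weight is $2$. The lower vertices of weight $2$ are the left ports of the $d_t$ and of $b_1,\dots,b_r$, and these receive two edges. All remaining vertices receive one. So the orientation is admissible. Every vertex lies on a directed cycle through $o$, so it is strongly connected.

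We extract the coefficient in \eqref{eq:kappa} one variable at a time, from left to right. Write $[h^n]$ for the coefficient of $h^n$. We may delete the upper loops and give every upper vertex weight $1$. Squares of variables of weight $1$ may be discarded. If $\theta$ has degree at most one in $h$, then
\[
[h]\ \theta(h)(h+h')=\theta(h'),
\]
so passing a vertex of weight $1$ along a path merely renames the variable.

Eliminating $o$ leaves $h+k$, where $h$ and $k$ are the current upper and lower variables. Suppose that we have reached $\alpha h+k$, with $k$ the variable at the right port of $b_t$. Let $u,k'$ be the variables at the left and right ports of $d_t$. Eliminating $c_t$ and $c_t'$ gives the factor $(k+u)^2$, and
\[
[ku^2]\ (\alpha h+k)(k+u)^2(u+k')=2\alpha h+k' .
\]
Now advance $h$ to whichever of $y_t',z_t'$ has not been frozen, and let $u',k''$ be the variables at the ports of $b_{t+1}$. The rung or loop contributes $\varepsilon_th+u'$. Modulo $h^2$ we find
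\[
[k'u'^2]\ (2\alpha h+k')(k'+u')(\varepsilon_th+u')(u'+k'')=(2\alpha+\varepsilon_t)h+k'' .
\]
So $\alpha$ starts at $1$ and is replaced by $2\alpha+\varepsilon_t$ at step $t$. Finally $o'$ contributes $h+k$, and $[hk]\,(\alpha h+k)(h+k)=\alpha+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The rank and length are given by Lemma \ref{lem:size}. Every $\kappa$ with $2^r<\kappa\le2^{r+1}$ equals $\kappa_\varepsilon$ for some $\varepsilon$. By Proposition \ref{prop:slice} and $r$ applications of Lemma \ref{lem:freeze}, an open subset of $X$ is the product of $Y_\varepsilon$ with a smooth variety. The map $X_{w_r}\to X$ is smooth and surjective. Hence some costalk of $\ic(X_{w_r},\Z)$ is a shift of the costalk of $\ic(Y_\varepsilon,\Z)$ at $0$. It has $\Z/\kappa\Z$ as a cohomology group, by Proposition \ref{prop:local} and Lemma \ref{lem:count}.

Every prime $p\le2^{r+1}$ has a multiple in $(2^r,2^{r+1}]$. The last assertion now follows from Lemma \ref{lem:parity}.
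\end{proof}

\section{Optimality}\label{sec:opt}

The first half of Theorem \ref{thm:sharp} follows from Theorem \ref{thm:main}. For the second half we bound denominators, in the spirit of \cite{F} and \cite[\S4I]{GLTV}.

Let $\ell(w)\le L$. A reduced expression for $w$ involves at most $2L$ strands, and deleting unused strands does not change $X_w$ up to isomorphism. So we may take $N=2L$. By considering Lehmer codes we see that $S_{2L}$ has at most $\binom{3L}{L}\le8^L$ elements of length at most $L$. In view of Lemma \ref{lem:parity}, it is enough to prove the following.

\begin{prop}
For each $w\in S_{2L}$ with $\ell(w)\le L$ there is a positive integer $\Delta_w$ with $\log\Delta_w\le2^{O(L)}$, such that $\pH_w=\uH_w$ for all primes $p>2L$ not dividing $\Delta_w$.
\end{prop}

\begin{proof}
Call an integer \emph{small} if it has at most $2^{O(L)}$ binary digits; all implied constants are absolute. Consider a linear system with $2^{O(L)}$ unknowns and small integer coefficients. By Cramer's rule, the homogeneous solutions have a basis of vectors with small integer entries. If the system is consistent, it has a solution with a small common denominator.

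Let $D$ be as in \eqref{eq:D}. On $R\otimes_{R^{s_i}}D'=(1\otimes D')\oplus(x_i\otimes D')$ the elements $x_i$ and $x_{i+1}$ act by
\[
\begin{pmatrix}0&-x_ix_{i+1}\\1&x_i+x_{i+1}\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}x_i+x_{i+1}&x_ix_{i+1}\\-1&0\end{pmatrix},
\]
and the other variables act diagonally. If $\beta\ge1$ bounds the absolute column sums of the matrices on $D'$, then $(\beta+1)^2-1$ bounds the new ones. Hence the $x_i$ act on $D$ by matrices with small entries. So the algebra $E$ of degree zero $R$-endomorphisms of $D\otimes\Q$ has a basis $\psi_1,\dots,\psi_n$ of matrices with small integer entries.

Let $\chi:E\to\Q$ be the action on $D^0\otimes\Q$. Let $e\in E$ be a projector onto $D_w(\Q)$ and let $m$ be its rank. For $\psi\in E$, the endomorphism $e\psi e$ of the indecomposable module $D_w(\Q)$ has $\chi(\psi)$ as an eigenvalue, and hence as its only eigenvalue. So $\phi=e$ solves the system
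\[
\phi\in E,\qquad\tr(\phi\psi_j)=m\chi(\psi_j)\quad(1\le j\le n).
\]
Choose a solution $\phi$ whose entries have a small common denominator $\Delta_w$. Then $\phi-e$ lies in the kernel of the trace form, which is an ideal consisting of nilpotent elements. Therefore $\chi(\phi)=1$ and $\tr(\phi^k)=m$ for all $k\ge1$. The characteristic polynomial of $\phi$ is thus $(t-1)^m$ times a power of $t$.

If $p\nmid\Delta_w$ we may reduce $\phi$ modulo $p$. Its generalised $1$-eigenspace is a graded summand of $D\otimes\F_p$ of dimension $m$ which contains $D^0\otimes\F_p$. So $\dim D_w(\F_p)\le m$, and \eqref{eq:dim} applies.
\end{proof}

\section{Lusztig conjecture}\label{sec:lusztig}

For $p>N$, the indecomposable projective object $P(w)$ in Soergel's subquotient around the Steinberg weight of $SL_N$ has character $\pH_w|_{v=1}$. Lusztig's conjecture predicts $\uH_w|_{v=1}$; see \cite[Proposition 7.2]{W}. By \eqref{eq:pcan} and Theorem \ref{thm:main}, one element of the Weyl group gives a counter-example in exponentially many characteristics.

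\begin{cor}
For every prime $p$ with $21r+9<p\le2^{r+1}$, the character of $P(w_r)$ differs from the one predicted by Lusztig's conjecture for $SL_{21r+9}$.
\end{cor}

\section{James conjecture}\label{sec:james}

We prove Theorem \ref{thm:james} by passing through KLR algebras, following the link with parity sheaves used in \cite{WJ}. The aim is to reach a cyclotomic quotient of bounded level.

Let $p$ be large, $r=\lfloor\log_2p\rfloor$ and $N=21r+9$, so that $2N\le p$. By Theorem \ref{thm:main} there is $\sigma<w_r$ with ${}^pa_{\sigma,w_r}\ne0$. Let $d$ be as in Lemma \ref{lem:size}.

Consider the quiver $1\to2\to\dots\to N\leftarrow\dots\leftarrow2N-1$ with dimension vector $\alpha=(1,2,\dots,N,\dots,2,1)$. The representations in which all maps are injective form an open set. Modulo change of basis away from the vertex $N$, this is the space of pairs of flags in $\C^N$. Its orbits are indexed by $S_N$.

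For a word $\bi$ of content $\alpha$, consider the smooth variety of representations equipped with a composition series of type $\bi$, read from the bottom. Let $\pi_\bi$ be the proper map forgetting the series. By \cite{Mak}, over any field the complexes $R\pi_{\bi*}\Bbbk$ are parity, and the extension algebra of their sum is the KLR algebra $R_\alpha$. The simple graded $R_\alpha$-modules $L$ correspond to orbits, and $\dim e(\bi)L$ counts the shifts of the corresponding parity sheaf among the summands of $R\pi_{\bi*}\Bbbk$. The characters $\ch L=(\dim e(\bi)L)_\bi$ are linearly independent \cite{KL}.

Write $L_0(y)$ and $L_p(y)$ for the simple modules attached to $y\in S_N$ over $\C$ and $\F_p$. The stalks of $R\pi_{\bi*}\Bbbk$ have the same dimensions over both fields. Comparing them on the open set gives
\[
\ch L_0(\sigma)=\sum_{y\in S_N}{}^pa_{\sigma,y}(1)\ch L_p(y).
\]
At least two terms are non-zero. Hence
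\begin{equation}\label{eq:red}
\ch L_0(\sigma)\text{ is not the character of a simple graded module over }\F_p .
\end{equation}

\begin{lem}\label{lem:level}
$L_0(\sigma)$ is a module over the cyclotomic quotient $R_\alpha^\Lambda$, where $\Lambda=d\varpi_N$.
\end{lem}

\begin{proof}
A simple module $L$ factors through $R^\Lambda_\alpha$ if and only if, for each vertex $i$, no word with $e(\bi)L\ne0$ begins with more than $\langle\Lambda,\alpha_i^\vee\rangle$ copies of $i$ \cite[\S2]{LV}. So suppose that a shift of the intersection cohomology complex of the orbit $\sigma$ is a summand of $R\pi_{\bi*}\C$. As all maps are injective on this orbit, $\bi$ begins with $N$. Suppose it begins with $n$ copies of $N$. We must show that $n\le d$.

Take the point $\rho$ of the orbit given by the flags of the ordered bases $(e_j)$ and $(e_{\sigma(j)})$. Define $\xi\in\End(\C^N)$ by $\xi e_{\sigma(j)}=e_{\sigma(j-d)}$ for $j>d$, and $\xi e_{\sigma(j)}=0$ for $j\le d$. By Lemma \ref{lem:size}, $\xi$ is nilpotent and preserves both flags. It therefore defines a covector at $\rho$ conormal to the orbit. Its value on the variation which replaces the map $\rho_{N-1}:\C^{N-1}\to\C^N$ by $(1+t\gamma)\rho_{N-1}$ is $\tr(\xi\gamma)$.

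This covector lies in the singular support of our summand, and hence in that of $R\pi_{\bi*}\C$. By \cite[Proposition 5.4.4]{KSch}, its pull-back under $\pi_\bi$ vanishes at some composition series of $\rho$ of type $\bi$. The $n$-th term of this series is a subspace $K\subset\C^N$ of dimension $n$, placed at the vertex $N$. If $\gamma$ has image in $K$, the above variation preserves the series, and so $\tr(\xi\gamma)=0$. Thus $K\subset\ker\xi$, and $n\le d$.
\end{proof}

The modules of the groups $S_k$ over $\F_p$ carry a categorical action of $\widehat{\mathfrak{sl}}_p$, given by $i$-induction $\mathsf F_i$ and $i$-restriction $\mathsf E_i$. So do the modules of their Hecke algebras at a complex primitive $p$-th root of unity \cite{CR,R1}. We restrict to $\mathfrak{sl}_{2N}$ and use the theory of minimal categorifications in the following form (see \cite[\S5.1]{R1}, \cite[\S4]{R2} and \cite{KK}). If $M$ has weight $\Lambda$, is killed by $\mathsf E_1,\dots,\mathsf E_{2N-1}$ and has only scalar endomorphisms, then
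\begin{equation}\label{eq:min}
\End\Big(\bigoplus_\bi\mathsf F_\bi M\Big)\cong R_\alpha^\Lambda ,
\end{equation}
with $e(\bi)$ corresponding to the projection onto $\mathsf F_\bi M$.

\begin{proof}[Proof of Theorem \ref{thm:james}]
On an abacus with runners $0,\dots,p-1$, place $d$ beads at the top of each of the first $N$ runners, and none elsewhere. This defines a $p$-core $\mu$ with $|\mu|\le d^2Np$. Number the residues so that $\mathsf F_i$ moves beads from runner $i-1$ to runner $i$. For $1\le i\le2N-1$ the core has no removable $i$-node. It has $d$ addable $i$-nodes if $i=N$, and none otherwise.

In both settings the Specht module $M$ of $\mu$ is simple and projective, and satisfies the hypotheses of \eqref{eq:min}. Put $k=|\mu|+N^2$, so that $k=O(p\log p)$ and $k<p^2$. The module $\bigoplus\mathsf F_\bi M$ is projective. Hence the functor $\Phi=\Hom(\bigoplus\mathsf F_\bi M,-)$ sends simple modules to simple $R^\Lambda_\alpha$-modules or to zero, and every simple $R_\alpha^\Lambda$-module arises in this way. (We identify left and right modules using the anti-involution of $R_\alpha^\Lambda$ which fixes its generators. As this algebra is finite-dimensional, its simple modules can be graded.)

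By Lemma \ref{lem:level} there is a simple module $S$ for the Hecke algebra of $S_k$ with $\Phi(S)\cong L_0(\sigma)$. By adjunction, $\dim e(\bi)\Phi(S)$ is the multiplicity of $M$ in an iterated $i$-restriction of $S$. This number is unchanged by reduction modulo $p$. If the reduction of $S$ were simple, its image under $\Phi$ would be a simple module over $\F_p$ with character $\ch L_0(\sigma)$. This contradicts \eqref{eq:red}. Finally, every block of $S_k$ has weight at most $k/p$.
\end{proof}

\begin{thebibliography}{GLTV}

\bibitem[BT]{BT} J.~Baine and D.~Tubbenhauer, \emph{Torsion proliferation}, arXiv:2609.31781.

\bibitem[CR]{CR} J.~Chuang and R.~Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. 167 (2008), 245--298.

\bibitem[F]{F} P.~Fiebig, \emph{An upper bound on the exceptional characteristics for Lusztig's character formula}, J. Reine Angew. Math. 673 (2012), 1--31.

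\bibitem[GLTV]{GLTV} T.~Goertzen, A.~Lacabanne, D.~Tubbenhauer and P.~Vaz, \emph{Hexagonal webs, Schubert torsion and Kazhdan--Lusztig coefficients}, arXiv:2612.26103.

\bibitem[J]{James} G.~James, \emph{The decomposition matrices of $GL_n(q)$ for $n\le10$}, Proc. London Math. Soc. 60 (1990), 225--265.

\bibitem[JW]{JW} L.~T.~Jensen and G.~Williamson, \emph{The $p$-canonical basis for Hecke algebras}, Contemp. Math. 683 (2017), 333--361.

\bibitem[JMW]{JMW} D.~Juteau, C.~Mautner and G.~Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. 27 (2014), 1169--1212.

\bibitem[KK]{KK} S.-J.~Kang and M.~Kashiwara, \emph{Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. 190 (2012), 699--742.

\bibitem[KSa]{KSa} M.~Kashiwara and Y.~Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. 89 (1997), 9--36.

\bibitem[KSc]{KSch} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

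\bibitem[KL]{KL} M.~Khovanov and A.~Lauda, \emph{A diagrammatic approach to categorification of quantum groups I}, Represent. Theory 13 (2009), 309--347.

\bibitem[LV]{LV} A.~Lauda and M.~Vazirani, \emph{Crystals from categorified quantum groups}, Adv. Math. 228 (2011), 803--861.

\bibitem[M]{Mak} R.~Maksimau, \emph{Canonical basis, KLR algebras and parity sheaves}, J. Algebra 422 (2015), 563--610.

\bibitem[R1]{R1} R.~Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.

\bibitem[R2]{R2} R.~Rouquier, \emph{Quiver Hecke algebras and 2-Lie algebras}, Algebra Colloq. 19 (2012), 359--410.

\bibitem[S]{Soe} W.~Soergel, \emph{On the relation between intersection cohomology and representation theory in positive characteristic}, J. Pure Appl. Algebra 152 (2000), 311--335.

\bibitem[W1]{WB} G.~Williamson, \emph{Modular intersection cohomology complexes on flag varieties}, with an appendix by T.~Braden, Math. Z. 272 (2012), 697--727.

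\bibitem[W2]{WJ} G.~Williamson, \emph{On an analogue of the James conjecture}, Represent. Theory 18 (2014), 15--27.

\bibitem[W3]{W} G.~Williamson, \emph{Schubert calculus and torsion explosion}, with a joint appendix with A.~Kontorovich and P.~J.~McNamara, J. Amer. Math. Soc. 30 (2017), 1023--1046.

\bibitem[W4]{WT} G.~Williamson, \emph{On torsion in the intersection cohomology of Schubert varieties}, J. Algebra 475 (2017), 207--228.

\end{thebibliography}
\end{document}
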